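\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\fr}{\lessdot}
\newcommand{\sq}{\sqsubseteq}
\newcommand{\rest}{{\restriction}}
\newcommand{\up}{{\uparrow}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\bA}{\mathbf A}
\newcommand{\bJ}{\mathbf J}
\newcommand{\fA}{\mathfrak A}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Categoricity at the Hanf Number, Free Cubes and Cohen Reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

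\begin{abstract}
Shelah's categoricity conjecture says that categoricity of an AEC in one cardinal $\mu\geq\beth_{(2^{LST})^+}$ transfers
\begin{enumerate}
\item upward, to all larger cardinals, and
\item downward, to $\beth_{(2^{LST})^+}$.
\end{enumerate}
It was recently shown that some threshold works in ZFC, and that the conjectured one fails under CH.

We prove that after adding supercompact many Cohen reals, (1) holds for every AEC whose $LST$-number is below the continuum, and (2) holds for every such AEC that is definable. No amalgamation, tameness or absence of maximal models is assumed. Hence, relative to a supercompact cardinal, the conjecture for AECs that have countable $LST$-number and are ordinal definable from a real is independent of ZFC.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The main test problem in the classification theory of abstract elementary classes (AECs) is due to Shelah \cite[N.4]{shh}. Write $h(\lambda)=\beth_{(2^\lambda)^+}$. An AEC with $LST$-number $\lambda$ and a model of this cardinality has arbitrarily large models.

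\begin{conjecture}\label{conj}
If an AEC $K$ is categorical in some cardinal $\geq h(LST(K))$, then it is categorical in every cardinal $\geq h(LST(K))$.
\end{conjecture}

Shelah's plan was to carry a good non-forking frame from each cardinal to the next. A step of this kind replaces the order $\preceq$ of the class by a finer one. Jarden \cite{jar} proved that, given uniqueness triples, amalgamation and tameness, the two orders coincide. Grossberg and VanDieren \cite{grva} had used tameness and amalgamation to transfer categoricity from a successor. Shelah and Vasey \cite{shva} obtained categoricity transfer from strongly compact cardinals, and also from amalgamation together with the weak GCH.

For arbitrary AECs, the closest results are in two preprints of OpenAI.

\begin{fact}[{\cite[\S1.1]{oa2}}]\label{eventual}
An AEC that is categorical in unboundedly many cardinals is categorical in all sufficiently large cardinals.
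\end{fact}

\begin{fact}[{\cite[Theorem 1.1]{oa1}}]\label{ch}
Assume CH. Some AEC with $LST$-number $\aleph_0$ is categorical in all sufficiently large cardinals, but not in $h(\aleph_0)$.
\end{fact}

Fact \ref{eventual} yields a threshold, but no bound on it. Fact \ref{ch} shows that Conjecture \ref{conj} is not provable. We ask whether it is consistent.

An AEC with $LST$-number $\lambda$ is determined by its pairs $M\preceq N$ of cardinality at most $\lambda$. Code the vocabulary, and these pairs, by subsets of $\lambda$.

\begin{definition}
$K$ is \emph{definable from $x$} when the set of codes of these pairs is ordinal definable from $x$.
\end{definition}

For example, every $PC_{\aleph_0}$ class and every projective class is definable from a real. In the next two theorems the universe is obtained by adding $\kappa$ Cohen reals to a model in which $\kappa$ is supercompact.

\begin{theorem}\label{A}
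Suppose:
\begin{enumerate}
\item $K$ is an AEC with arbitrarily large models and $LST(K)<2^{\aleph_0}$, and
\item $K$ is categorical in some $\mu\geq 2^{\aleph_0}$.
\end{enumerate}
Then $K$ is categorical in every cardinal $\geq\max\{\mu,h(LST(K))\}$.
\end{theorem}

\begin{theorem}\label{B}
Suppose in addition that $K$ is definable from a bounded subset of $2^{\aleph_0}$. Then $K$ is categorical in every cardinal $\geq h(LST(K))$.
\end{theorem}

\begin{corollary}\label{C}
If the existence of a supercompact cardinal is consistent, then Conjecture \ref{conj}, for AECs that have countable $LST$-number and are definable from a real, is independent of ZFC.
\end{corollary}

\begin{proof}
It is consistent by Theorem \ref{B}. In $L$, CH holds and every set is ordinal definable, so there it fails by Fact \ref{ch}.
\end{proof}

We do not obtain the consistency of the whole of Conjecture \ref{conj}. Our downward transfer needs definability, and we say nothing about $LST$-numbers $\geq 2^{\aleph_0}$. The proofs of the two theorems depend on Fact \ref{eventual}, which is applied once, in Corollary \ref{tail}.

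The method is to single out \emph{free} models and an order $\sq$ between them, in the spirit of the theory of almost free modules \cite{ekme}. As in \cite{jar}, the central point is that the finer order agrees with $\preceq$. As in \cite{sh87} and \cite{shva}, we need uniqueness of amalgamation for cubes of every finite dimension. We obtain it from ultrapowers of the index orders by different measurable cardinals of the ground model. These ultrapowers commute, so an automorphism of any face of the resulting cube extends across the cube. Ultrapowers by a measurable cardinal were applied to categoricity by Kolman and Shelah \cite{kosh}. Making the continuum a cardinal of compactness for freeness, starting from a supercompact cardinal, goes back to Ben-David \cite{bd}.

Section 2 fixes the setting. In Section 3, we prove that strong embeddings in the categoricity cardinal are elementary. Sections 4 and 5 construct the free cubes, and Section 6 compares $\sq$ with $\preceq$. In Section 7, we study types and unions. Sections 8 and 9 prove Theorem \ref{A}, and Section 10 proves Theorem \ref{B}.

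\section{The Cohen Model}

\begin{hypothesis}
Throughout the paper:
\begin{enumerate}
\item $\kappa$ is supercompact in $W$, and $V=W[G]$, where $G$ is generic for the poset $Fn(\kappa,2)$ of finite partial functions;
\item in $V$, $(K,\preceq)$ is an AEC with $LST$-number $\lambda<\kappa$ and arbitrarily large models, and it is categorical in $\mu\geq\kappa$.
\end{enumerate}
\end{hypothesis}

A set is \emph{small} when its cardinality is less than $\kappa$. A model in $K$ is \emph{big} when its cardinality is $\mu$. For every small infinite $\rho$ we have $2^\rho=\kappa$, so $h(\rho)$ equals $H:=\beth_{\kappa^+}$. An embedding of models means a $\preceq$-embedding.

The first two facts come from Shelah's presentation theorem \cite[I.1]{shh} and Morley's method \cite[VII.5]{shc}.

\begin{fact}
There is an Ehrenfeucht--Mostowski functor $F$ from linear orders to $K$, given by a template that is coded by a subset of $\lambda$. Each element of $F(J)$ is a term in finitely many points of $J$, and $|J|\leq|F(J)|\leq|J|+\lambda$. If $J\subsetneq J'$, then $F(J)\prec F(J')$. We allow $J=\emptyset$.
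\end{fact}

\begin{fact}\label{morley}
Let $\fA$ be a structure with Skolem functions in a small vocabulary $\tau$. Let $P,Q$ be unary predicates with $|P^{\fA}|\geq\beth_{\kappa^+}(|Q^{\fA}|)$. For every $\nu\geq|\tau|$ there is a structure $\mathfrak B$ such that $|\mathfrak B|=|P^{\mathfrak B}|=\nu$, $|Q^{\mathfrak B}|\leq|\tau|$, and every finitely generated substructure of $\mathfrak B$ is isomorphic to a substructure of $\fA$.
\end{fact}

Small forcing preserves supercompactness. So, after moving an initial segment of $G$ into the ground model, we assume that the template of $F$ lies in $W$. Fix measurable cardinals $\lambda<\kappa_0<\kappa_1<\cdots<\kappa$ of $W$, and put
$$\theta=\sup_{i<\omega}\kappa_i,\qquad \chi=\theta^{+\omega}.$$
Both are small. We use two standard properties of the forcing. The first is homogeneity. The second comes from lifting a supercompactness embedding.

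\begin{fact}\label{forcing}
\mbox{}
\begin{enumerate}[(a)]
\item If $R\in W$ is a small subset of $\kappa$ and $x\in W[G\rest R]$, then $\varphi(x)$ holds in $V$ if and only if $Fn(\kappa,2)$ forces it over $W[G\rest R]$.
\item For every cardinal $\rho\geq\kappa$, some Cohen extension of $V$ has an inner model $V^*$ and an elementary embedding $j:V\to V^*$ with critical point $\kappa$, such that $j(\kappa)>\rho$, $j\rest\rho\in V^*$ and $\mathcal P(\rho)^V\subseteq V^*$.
\end{enumerate}
\end{fact}

\section{Strong Embeddings are Elementary}

Let $\mathcal L$ consist of the formulas with a small set of free variables that are built as follows. Start with the atomic formulas and the formulas `$\bar x$ enumerates a $\preceq$-submodel'. Close under negation, conjunction of any set of formulas, and quantification over small tuples.

When $\mu^{<\kappa}=\mu$, the next proposition is known from \cite{kue} and \cite[IV]{shh}. For the difficulty at other cardinals, see \cite{bova}. We overcome it by reflection.

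\begin{proposition}\label{elementary}
If $D\preceq D'$ are big, then $D$ is an $\mathcal L$-elementary submodel of $D'$.
\end{proposition}

\begin{proof}
We use induction on formulas, for all pairs at once. The initial case holds by coherence, and only the quantifier needs an argument. Suppose that $\varphi$ is preserved, $\bar a\in D$, and $\exists\bar y\,\varphi(\bar a,\bar y)$ holds in $D'$ but not in $D$. Let $\rho\geq\lambda$ be a small bound on the lengths of $\bar a$ and $\bar y$.

By categoricity there is a continuous chain $\gen{D_\alpha:\alpha<\mu^+}$ with tuples $\bar a_\alpha$ such that $(D_\alpha,D_{\alpha+1},\bar a_\alpha)\cong(D,D',\bar a)$. By Fodor's lemma, one $D_\beta$ includes $\bar a_\alpha$ for $\mu^+$ many $\alpha>\beta$. Take $j$ as in Fact \ref{forcing}(b), for $\mu^+$. In $V^*$, the set $j[D_\beta]$ has cardinality $\mu<j(\kappa)$, and it includes $j(\bar a_\alpha)$ for these $\mu^+$ many indices. By elementarity there are a small $\nu>\rho$ and a set $S\subseteq D_\beta$ of cardinality $\nu$ that includes $\bar a_\alpha$ for $\nu^+$ many $\alpha>\beta$. Let $\Gamma$ consist of the first $\nu^+$ of these, and let $\delta=\sup\Gamma$.

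Identify $D_\delta$ with $F(\mu)$, and take $J\subseteq\mu$ of cardinality $\nu$ with $S\subseteq F(J)$. Let $J^*$ be the set of ordinals $\gamma+i<\mu$, where $\gamma$ is the supremum of a subset of $J$ and $i<\rho^+$. Then $|J^*|=\nu$, and for every $s\subseteq\mu$ of cardinality at most $\rho$ there is an order embedding $J\cup s\to J^*$ over $J$. The induced map preserves $\varphi$. Indeed, two copies of $\mu$ can be amalgamated along this embedding, and the induction hypothesis applies to the resulting big models.

So for every $\alpha\in\Gamma$ there is $\bar b\in F(J^*)$ with $D_\delta\models\varphi(\bar a_\alpha,\bar b)$. But $F(J^*)\subseteq D_\alpha$ for some $\alpha\in\Gamma$. Then $D_\alpha\models\exists\bar y\,\varphi(\bar a_\alpha,\bar y)$, a contradiction.
\end{proof}

A partial map between big models is \emph{elementary} when its domain is small and it preserves $\mathcal L$. Since $\mathcal L$ has arbitrary conjunctions, such a map extends to one with any given small set added to its domain or range. For small $J$, we evaluate $\mathcal L$ on $F(J)$ inside any big $F(J')$ with $J\subseteq J'$. By Proposition \ref{elementary} and amalgamation of linear orders, the choice of $J'$ does not matter.

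Let $I$ be $\theta^{<\omega}$ with the lexicographic order. The cone above any node is an interval isomorphic to $I$. By induction, every ordinal below $\theta^+$ embeds into $I$.

\begin{definition}
An order $J'\supseteq J$ is \emph{rich over} $J$ when $I$ embeds into an interval of $J'$ that is disjoint from $J$.
\end{definition}

\begin{proposition}\label{rich}
If $J_1,J_2$ have cardinality $\theta$ and are rich over $J$, then $F(J_1)\cong F(J_2)$ over $F(J)$.
\end{proposition}

\begin{proof}
Let $C_m$ be the convex hull in $J_1$ of the copy of the cone above $\gen m$. Put $J^k=J_1-\bigcup_{k\leq m<\omega}C_m$. These orders include $J$ and increase to $J_1$.

Insert $\mu$ into $J^k$ at the cut of $C_k$. This gives a big model, so it realizes every $\mathcal L$-type of a $\theta$-tuple over $F(J^k)$. A realization uses at most $\theta$ inserted points, and they can be moved into $C_k$. Hence $F(J^{k+1})$ realizes all these types. The same holds for $J_2$. Now go back and forth $\omega$ times with elementary maps, starting from the identity on $F(J)$.
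\end{proof}

\section{Commuting Ultrapowers}

A \emph{cube} on a finite set $u$ is a family $\bA=\gen{A_t:t\subseteq u}$ of models with $A_t\preceq A_{t'}$ for $t\subseteq t'$. Its \emph{boundary} is the subfamily with $t\neq u$. An isomorphism of cubes, or of boundaries, is a family of isomorphisms that commute with the inclusions. If $A_t\preceq A'_t$ for all $t$, then $(\bA,\bA')$ is a cube with one more coordinate. Its \emph{lower face} is $\bA$ and its \emph{upper face} is $\bA'$.

In $W$, fix a normal measure $U_i$ on each $\kappa_i$. Let $J\in W$ be a linear order of cardinality $\theta$. For finite $u\subseteq\omega$, let $T_uJ$ be the ultrapower of $J$, computed in $W$, by the product of the $U_i$ for $i\in u$. Its cardinality is $\theta$, because $\theta$ is a strong limit of cofinality $\omega$ in $W$. For $t\subseteq u$ we regard $T_tJ$ as a suborder of $T_uJ$.

For $i<k$, the measure $U_k$ is $(2^{\kappa_i})^+$-complete in $W$. So the product measure is generated by boxes, and the ultrapowers commute:
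$$T_iT_uJ=T_{u\cup\{i\}}J\quad\text{for every }i\notin u,$$
compatibly with the inclusions.

\begin{claim}\label{Trich}
If $I$ embeds into $J$ and $u\neq\emptyset$, then $T_uJ$ is rich over $\bigcup_{t\subsetneq u}T_tJ$.
\end{claim}

\begin{proof}
Assume $I\subseteq J$, and view each $x\in\prod_{i\in u}\kappa_i$ as a node of $I$. Send $\eta\in I$ to the class of the function $x\mapsto x^\frown\eta$. This is an order embedding. If the class of $f$ lies between two of its values, then for all $x$ in a box, $f(x)$ lies in the convex hull of the cone above $x$. These hulls are disjoint, so $f$ is injective on the box. Hence its class is in no $T_tJ$ with $t\subsetneq u$.
\end{proof}

The measures lie in $W$, but the isomorphisms that interest us lie in $V$. The spare Cohen reals allow us to take their ultrapowers anyway.

\begin{proposition}\label{lift}
Let $i<\omega$. Suppose we are given finitely many isomorphisms $f:F(J)\to F(J')$, where the orders have cardinality $\theta$, and they and their inclusions lie in $W$. Then each $f$ extends to an isomorphism $f^*:F(T_iJ)\to F(T_iJ')$, in such a way that $f\subseteq g$ implies $f^*\subseteq g^*$, and identity maps extend to identity maps.
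\end{proposition}

\begin{proof}
The maps lie in $W[G\rest R]$ for a small $R\in W$. Let $j:W\to W'$ be the ultrapower embedding given by $U_i$. In $W$, choose an injection $\pi:j(R)\to\kappa$ with $\pi(j(\xi))=\xi$ for $\xi\in R$. The pullback $G'$ of $G$ along $\pi$ is generic over $W'$, and it includes $j[G\rest R]$. So $j$ lifts to an elementary embedding $W[G\rest R]\to W'[G']\subseteq V$. It fixes the template, and $j(J)$ is $T_iJ$. Put $f^*=j(f)$.
\end{proof}

In particular, for cubes $\bJ,\bJ'\in W$ of orders of cardinality $\theta$:
\begin{equation}\tag{$*$}
F\bJ\cong F\bJ'\ \Longrightarrow\ (F\bJ,FT_i\bJ)\cong(F\bJ',FT_i\bJ').
\end{equation}

\begin{definition}
Let $Q_u=\gen{F(T_tI):t\subseteq u}$. A cube is \emph{standard} when, after renaming its coordinates, it is isomorphic to some $Q_u$.
\end{definition}

The proof of Clause (b) below is modelled on Moore's proof that simplicial groups are Kan complexes \cite[\S17]{may}.

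\begin{proposition}\label{standard}
\mbox{}
\begin{enumerate}[(a)]
\item Every bijection $u\to v$ is induced by an isomorphism $Q_u\to Q_v$. The lower and upper faces of a standard cube are standard.
\item Every isomorphism between the boundaries of two standard cubes extends to an isomorphism of the cubes.
\item Let $\gen{\bA_\alpha:\alpha\leq\delta}$ be a continuous chain of cubes, where $0<\delta<\theta^+$. If each $(\bA_\alpha,\bA_{\alpha+1})$ is standard, then so is $(\bA_0,\bA_\delta)$.
\item Let $(\bA,\bA')$ be standard, and let $v$ be a nonempty set of coordinates of $\bA$. The cube obtained from $\bA$ by replacing $A_t$ with $A'_t$ for all $t\supseteq v$ is standard.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By Proposition \ref{rich} and Claim \ref{Trich}, $Q_{\{i\}}\cong Q_{\{k\}}$. By $(*)$, $Q_{u\cup\{i\}}\cong Q_{u\cup\{k\}}$ for $i,k\notin u$. Every bijection is a composition of such replacements. Next, $F(J)\cong F(I)$ whenever $|J|=\theta$ and $I$ embeds into $J$, since both orders are rich over $\emptyset$. Taking $J=T_iI$ and using $(*)$, we see that the upper faces are standard. For the lower faces this is clear.

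(b) Let $f$ be an automorphism of the boundary of $Q_u$. Suppose that an automorphism $g$ of $Q_u$ agrees with $f$ on the faces $Q_{u-\{k\}}$ for $k\in v$, and let $i\in u-v$. The automorphism $c=g^{-1}f$ of $Q_{u-\{i\}}$ is the identity on $Q_{u-\{i,k\}}$ for $k\in v$. Proposition \ref{lift} extends $c$ to an automorphism $c^*$ of $Q_u$ that is the identity on $Q_{u-\{k\}}$ for $k\in v$. Then $gc^*$ agrees with $f$ on the faces indexed by $v\cup\{i\}$. Start from $v=\emptyset$ and continue until $v=u$.

Applying (b) vertex by vertex, we also see that an isomorphism between lower faces of two standard cubes extends to the cubes.

(c) Use induction on $\delta$. By the induction hypothesis we may pass to a closed subchain, so we assume $\delta<\theta$. By the last remark, any two such chains of the same length and dimension are isomorphic. So one example suffices.

Let $I_\alpha$ be the sum of $1+\alpha$ copies of $I$. For $\alpha<\beta$, both $I_\beta$ and $T_iI_\alpha$ are rich over $I_\alpha$, and $F(I_\alpha)\cong F(I)$. Hence $(F(I_\alpha),F(I_\beta))$ is standard. Choose $u$ of the right size with $\kappa_i>\delta$ for all $i\in u$. Then the cubes $\gen{F(T_tI_\alpha):t\subseteq u}$ form a continuous chain, and by $(*)$ all its pairs are standard.

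(d) Let $i\notin v$. Both $T_vI$ and $T_{v\cup\{i\}}I$ are rich over $\bigcup_{t\subsetneq v}T_tI$. This settles the case in which $v$ is the set of all coordinates of $\bA$. The remaining coordinates are added by $(*)$.
\end{proof}

\section{Free Cubes}

A \emph{free system} on a set $X$ is a directed system $\gen{B_s:s\in[X]^{<\omega}}$ in which each cube $\gen{B_t:t\subseteq s}$ is standard. Free systems exist, by induction on $|s|$. Indeed, by Proposition \ref{standard}(b), the part already built below $s$ is isomorphic to the boundary of a standard cube, and we attach the top of that cube. Passing to the direct limit, we regard the maps as inclusions. For $Z\subseteq X$, put
$$B(Z)=\bigcup\{B_s:s\in[Z]^{<\omega}\}.$$

The same induction shows that a bijection $\pi$ of index sets is induced by an isomorphism of free systems. If $\pi$ is a permutation fixing $Z$ pointwise, this isomorphism can be chosen to fix $B(Z)$ pointwise. We call it a \emph{symmetry}. So we may work with a single free system, on an index set as large as we need.

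\begin{definition}
Let $\rho\geq\theta$. A cube on $u$ is \emph{free of cardinality $\rho$} when it is isomorphic to $\gen{B(X_t):t\subseteq u}$, where $X_t=\bigcup_{v\subseteq t}Y_v$, the sets $Y_v$ are disjoint, $|Y_v|=\rho$ for $|v|\leq1$, and $|Y_v|\leq\rho$ otherwise.
\end{definition}

The passage to larger cardinals in the next proof follows Shelah \cite{sh87}.

\begin{proposition}\label{unique}
Every isomorphism between the boundaries, or between lower faces, of two free cubes of cardinality $\rho$ extends to the cubes.
\end{proposition}

\begin{proof}
The statement for faces follows from that for boundaries, vertex by vertex. We use induction on $\rho$, for all dimensions at once.

For $\rho=\theta$, it suffices to show that free cubes are standard. First let $Y_0,\dots,Y_{m-1}$ be disjoint nonempty sets of cardinality at most $\theta$. We claim that $t\mapsto B(\bigcup_{i\in t}Y_i)$ is standard. Use induction on the multiset of the cardinalities $|Y_i|$. If all are $1$, this is the definition. Otherwise, say $|Y_0|>1$, and list $Y_0=\{y_\alpha:\alpha<|Y_0|\}$. Adding the $y_\alpha$ one at a time gives a continuous chain. Its first step has the blocks $\{y_0\},Y_1,\dots,Y_{m-1}$. For $\alpha>0$, its step at $\alpha$ is an upper face of the cube with the blocks $\{y_\beta:\beta<\alpha\},\{y_\alpha\},Y_1,\dots,Y_{m-1}$. So all the steps are standard, and Proposition \ref{standard}(c) proves the claim.

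Now give each nonempty $Y_v$ a coordinate of its own. Remove the coordinate of $Y_\emptyset$ by passing to the upper face. Remove those of the $Y_v$ with $|v|\geq2$ by Proposition \ref{standard}(d). The result is the given cube.

For $\rho>\theta$, take a continuous chain $\gen{E_\alpha:\alpha<\rho}$ of elementary submodels of a large rank of $V$, containing the data, such that $E_\alpha\in E_{\alpha+1}$, $\alpha\cup\theta\subseteq E_\alpha$ and $|E_\alpha|=|\alpha|+\theta$. The traces of either cube on $E_\alpha$ and $E_{\alpha+1}$ form a free cube of cardinality $|E_\alpha|$, with one more coordinate. We extend the given isomorphism to the traces on $E_\alpha$, by induction on $\alpha$. For $\alpha=0$, use the case $\rho=\theta$. At a successor, the given map and the previous extension together form a boundary isomorphism, and the induction hypothesis applies. At limits take unions.
\end{proof}

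We note that $|B(Z)|=|Z|+\theta$. Indeed, let $Z_0$ be countably infinite. For $x\notin Z_0$, the extension $B(Z_0)\preceq B(Z_0\cup\{x\})$ is standard, hence proper. An element common to two of these extensions lies in $B(Z_0)$, because a symmetry fixes one of its finite supports and moves the other into $Z_0$.

\begin{corollary}\label{extend}
Let $\theta\leq|Z|$, and let the unions below be disjoint.
\begin{enumerate}[(a)]
\item If $|Z|=|Z'|\leq|X|=|X'|$, then every isomorphism $B(Z)\to B(Z')$ extends to an isomorphism $B(Z\cup X)\to B(Z'\cup X')$.
\item If $|Y|=|Y'|=|Z|\leq|X|$, then every isomorphism $B(Z\cup Y)\to B(Z\cup Y')$ over $B(Z)$ extends to an isomorphism $B(Z\cup Y\cup X)\to B(Z\cup Y'\cup X)$ over $B(Z\cup X)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Cut $X$ and $X'$ into equally many blocks of cardinality $|Z|$. Extend the map to finite unions of blocks by Proposition \ref{unique}, using induction on the number of blocks. Then take the directed union.
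\end{proof}

\begin{definition}
A model is \emph{free} when it is isomorphic to some $B(Z)$ with $|Z|\geq\theta$. Such an isomorphism is a \emph{presentation}. We write $A\fr N$ when $(A,N)\cong(B(Z),B(Z\cup X))$ for disjoint $Z,X$ with $\theta\leq|Z|\leq|X|$. For free $A\preceq N$, we write $A\sq N$ when $A\fr N'$ and $N\fr N'$ for some $N'$.
\end{definition}

By Corollary \ref{extend}(a), a $\fr$-extension of $A$ is determined over $A$ by its cardinality. For the same reason, a continuous chain whose steps are $\fr$-extensions has a presentation $\gen{B(Z_\alpha)}_\alpha$. We call it a \emph{$\fr$-chain}. In particular $\fr$ is transitive, and the union of a $\fr$-chain is free.

\begin{proposition}\label{order}
\mbox{}
\begin{enumerate}[(a)]
\item If $A\sq N\fr N'$, then $A\fr N'$.
\item $\sq$ is a partial order. If $A\subseteq A'$ and $A,A'\sq N$, then $A\sq A'$. If $Z\subseteq Z'$ and $|Z|\geq\theta$, then $B(Z)\sq B(Z')$.
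\item If $A\sq N$ and $|A|<|N|$, then $A\fr N$.
\item If $A\sq N$, $A\fr N'$ and $|N|\leq|N'|$, then $N$ has a $\sq$-embedding into $N'$ over $A$. So $\sq$ has the amalgamation property.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $N''$ witness $A\sq N$. Intersecting it with an elementary submodel that includes $N$, we may assume $|N''|=|N|$. Then $N''$ is isomorphic over $N$ to a model $N_0$ with $N\fr N_0\fr N'$. So $A\fr N_0\fr N'$.

(b) Apply (a) to a $\fr$-extension of the largest model.

(c) A presentation of $N$ gives $N_0\fr N$ with $A\subseteq N_0$. Apply (b) and (a).

(d) By (a), a $\fr$-extension of $N$ of cardinality $|N'|$ is isomorphic to $N'$ over $A$.
\end{proof}

We use Proposition \ref{order} without further mention.

\section{The Relations $\preceq$ and $\sq$}

\begin{claim}\label{absolute}
If a cube in $V$ becomes isomorphic, in a Cohen extension of $V$, to a free cube of $V$, then it is free.
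\end{claim}

\begin{proof}
Use induction on the cardinality $\rho$ of the free cube. If $\rho=\theta$, copies of both cubes lie in some $W[G\rest R]$ with $R$ small. An isomorphism is added by $\theta$ Cohen reals over this model. By homogeneity any $\theta$ mutually generic Cohen reals add one, and $V$ contains such reals.

If $\rho>\theta$, take a chain $\gen{E_\alpha:\alpha<\rho}$ as in Proposition \ref{unique}, containing a name for the isomorphism. By the countable chain condition, the isomorphism respects the traces on each $E_\alpha$. By the induction hypothesis, consecutive traces form free cubes in $V$. Proposition \ref{unique} now builds an isomorphism in $V$, by induction on $\alpha$.
\end{proof}

\begin{claim}\label{reflect}
Let $A=B(Z)\preceq N$ be free models. If $B(Z_0)\sq N$ for every small $Z_0\subseteq Z$ of cardinality at least $\theta$, then $A\sq N$.
\end{claim}

\begin{proof}
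We may assume $|N|=|A|$. Let $N\fr N'$ and $A\fr A'$, where $N',A'$ have this cardinality too. Take $j$ as in Fact \ref{forcing}(b), for a cardinal $\geq|A|$.

Each $B_s$ is small, so $j[A]=j(B)(j[Z])$, and similarly for the other presentations. In $V^*$, the set $j[Z]$ has cardinality less than $j(\kappa)$, so $j[A]\sq j(N)$. Also $j[N]\sq j(N)$ and $j[N]\fr j[N']$. Hence $j[A]\fr j[N']$. So in $V^*$, the pairs $(j[A],j[N'])$ and $(j[A],j[A'])$ are isomorphic. By Claim \ref{absolute}, $A\fr N'$.
\end{proof}

By categoricity, every big model is free. The following theorem plays the part that the equality of $\preceq$ and $\preceq^{NF}_{\lambda^+}$ plays in \cite{jar}.

\begin{theorem}\label{agree}
If $D\preceq D'$ are big, then $D\sq D'$.
\end{theorem}

\begin{proof}
By Claim \ref{reflect}, it suffices to show $A\sq D'$ for a small $A\sq D$. Call a submodel of $D'$ \emph{typical} when it is the image, under an elementary map from $D$ to $D'$, of some $A'\sq D$ with $|A'|=|A|$. By Proposition \ref{elementary}, $A$ is typical.

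Extending the elementary map, first in its range and then in its domain, we see that every typical model has a typical $\fr$-extension including any given $|A|$ elements of $D'$. Fix a presentation $D'=B(Z)$. We can therefore build a $\fr$-chain $A=A_0\fr A_1\fr\cdots$ and increasing sets $Z_k\subseteq Z$ with $A_k\subseteq B(Z_k)\subseteq A_{k+1}$. Then $A\fr B(\bigcup_kZ_k)\sq D'$.
\end{proof}

The next claim says that a model is independent of all but a few generators of a larger one.

\begin{claim}\label{discard}
Suppose:
\begin{enumerate}
\item $Z\subseteq Z'$, $Y\cap Z'=\emptyset$ and $\theta\leq|Z|=|Z'|<|Y|$, and
\item $f:B(Z')\to N$ and $g:B(Z\cup Y)\to N$ are $\sq$-embeddings that agree on $B(Z)$.
\end{enumerate}
Then there are $Y'\subseteq Y$ with $|Y-Y'|\leq|Z|$, a model $N'\sqsupseteq N$ with $|N'|=|N|$, and a $\sq$-embedding $B(Z'\cup Y')\to N'$ that extends $f$ and $g\rest B(Z\cup Y')$.
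\end{claim}

\begin{proof}
Let $N\fr N'$ with $|N'|=|N|$. We may assume that $N'=B(Z\cup Y\cup X)$ and that $g$ is the inclusion. Choose $S\subseteq Y\cup X$ of cardinality $|Z|$ with $f[B(Z')]\fr B(Z\cup S)$. Extend $f$ to an isomorphism $B(Z'\cup T)\to B(Z\cup S)$, where $T$ is a new set of cardinality $|Z|$. Put $Y'=Y-S$. By Corollary \ref{extend}(b), this map extends by the identity on $B(Z\cup Y')$. Restrict the result to $B(Z'\cup Y')$.
\end{proof}

\begin{proposition}\label{smooth}
Let $B(Z)\preceq N$ be free models. If $B(Z')\sq N$ for all $Z'$ in a directed family with union $Z$, whose members have cardinality at least $\theta$, then $B(Z)\sq N$. In particular, the union of a $\fr$-chain of $\sq$-submodels of $N$ is a $\sq$-submodel of $N$.
\end{proposition}

\begin{proof}
Fix a subset $Z_*$ of cardinality $\theta$ of a member of the family. By Claim \ref{reflect}, it suffices to prove $B(Z_*\cup S)\sq N$ for small $S\subseteq Z$. We use induction on $\sigma=|S|$. The finite case holds by directedness.

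Otherwise, list $S$ in order type $\sigma$, and let $Z_i$ consist of $Z_*$ and the first $i$ elements of $S$. Then $B(Z_i)\sq N$ for $i<\sigma$. Replace $N$ by a small $\sq$-submodel including $B(Z_\sigma)$, and let $N_0$ be a big $\fr$-extension of it. Let $Y_0$ be a new set of cardinality $\mu$.

For $i\leq\sigma$, we choose a continuous chain of big models $N_i$, decreasing sets $Y_i$ with $|Y_0-Y_i|\leq|i|+\theta$, and embeddings
$$g_i:B(Z_i\cup Y_i)\to N_i.$$
Each $g_i$ fixes $B(Z_i)$, and for $k<i$ it agrees with $g_k$ on $B(Z_k\cup Y_i)$. By Theorem \ref{agree}, all these embeddings and inclusions are $\sq$-embeddings. So Claim \ref{discard} gives the successor step. At a limit, intersect the sets $Y_k$ and take unions. In the end $B(Z_\sigma)\sq N_\sigma$ and $N\sq N_\sigma$, so $B(Z_\sigma)\sq N$.
\end{proof}

\section{Types and Unions}

From now on, a \emph{type} is a Galois type of one element, in the class of free models ordered by $\sq$. We write $S(A)$ for the set of types over $A$. Let $Y$ be an infinite set disjoint from $Z$. By amalgamation, finite supports and symmetries, every type over $B(Z)$ is realized in $B(Z\cup Y)$. In particular $|S(A)|\leq|A|$.

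\begin{proposition}\label{stationary}
Let $Z_0\subseteq Z$ with $|Z_0|\geq\theta$, and let $Y\cap Z=\emptyset$. If $c,c'\in B(Z_0\cup Y)$ have the same type over $B(Z_0)$, then they have the same type over $B(Z)$.
\end{proposition}

\begin{proof}
We may assume $|Y|=|Z_0|\leq|Z-Z_0|$. Take $\sq$-embeddings $f,f'$ of $B(Z_0\cup Y)$ over $B(Z_0)$, into a model $N$ of the same cardinality, with $f(c)=f'(c')$. Both extend to isomorphisms from some $B(Z_0\cup Y\cup Y_1)$ onto one $\fr$-extension of $N$, where $|Y_1|=|Y|$. So an automorphism of $B(Z_0\cup Y\cup Y_1)$ over $B(Z_0)$ takes $c$ to $c'$. By Corollary \ref{extend}(b), it extends by the identity on $B(Z)$.
\end{proof}

Elements have finite supports, so we obtain a strong form of tameness.

\begin{corollary}\label{tame}
For distinct $p,q\in S(B(Z))$ there is a finite $s\subseteq Z$ such that $p\rest B(Z_0)\neq q\rest B(Z_0)$ whenever $s\subseteq Z_0\subseteq Z$ and $|Z_0|\geq\theta$.
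\end{corollary}

An \emph{AEC in $\rho$} satisfies the axioms of an AEC for models of cardinality $\rho$ and chains of length less than $\rho^+$ (see \cite[\S2]{jar}). The next claim is Shelah's argument that saturation implies model homogeneity \cite[II.1.14]{shh}.

\begin{claim}\label{absorb}
Suppose:
\begin{enumerate}
\item the free models of cardinality $\rho$ form an AEC in $\rho$ under $\sq$,
\item $\mathcal N$ is a family of such models, closed under unions of $\sq$-chains of length at most $\rho$, and
\item every type over a member of $\mathcal N$ is realized in a $\sq$-larger member.
\end{enumerate}
Then for every $A\in\mathcal N$ there are $A'\in\mathcal N$ and $D$ with $A\fr D\sq A'$.
\end{claim}

\begin{proof}
Let $A\fr D_0=\{d_i:i<\rho\}$. Build continuous chains $A_i\in\mathcal N$ and $D_i$, and increasing $\sq$-embeddings $g_i:A_i\to D_i$, starting from the inclusion of $A_0=A$. At stage $i$, realize the pullback of the type of $d_i$ over $g_i[A_i]$ in some $A_{i+1}$, and amalgamate so that the realization is sent to $d_i$. Put $A'=A_\rho$ and $D=g_\rho^{-1}[D_0]$.
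\end{proof}

The following is an analog of Harnik's theorem on unions of saturated models \cite{har}.

\begin{theorem}\label{unions}
For every $\rho\geq\chi$, the free models of cardinality $\rho$ form an AEC in $\rho$ under $\sq$.
\end{theorem}

\begin{proof}
Use induction on $\rho$. Let $N$ be free, and let $\gen{A_i:i<\sigma}$ be an increasing chain of $\sq$-submodels of $N$ of cardinality $\rho$, where $\sigma\leq\rho$ is regular. We show that $A=\bigcup_iA_i$ is free and $A\sq N$. This suffices, because any $\sq$-chain of length less than $\rho^+$ can then be embedded, step by step, into a free model of cardinality $\rho^+$.

Let $\mathcal N=\{D\sq N:D\subseteq A\}$. It is enough to prove the following for all sufficiently large cardinals $\nu<\rho$:
\begin{itemize}
\item[$(\dagger)$] for every $S\subseteq A$ of cardinality $\nu$ there are $D\fr D'$ in $\mathcal N$, of cardinality $\nu$, with $S\subseteq D$.
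\end{itemize}
Indeed, $(\dagger)$ and Proposition \ref{smooth} give a $\fr$-chain in $\mathcal N$ whose union is $A$, and so $A$ is free and $A\sq N$.

If $\sigma=\rho$, then $S$ lies in some $A_i$, and $(\dagger)$ is clear. So let $\sigma+\theta\leq\nu<\rho$. Using Proposition \ref{smooth} at limits, choose a $\fr$-chain $\gen{D_i:i<\sigma}$ of models of cardinality $\nu$ such that
\begin{equation}\tag{$\ddagger$}
D_i\sq A_i\quad\text{and}\quad S\cap A_i\subseteq D_{i+1}.
\end{equation}
Its union $D$ is in $\mathcal N$ and includes $S$. Write $D_i=B(Z_i)$ and $D=B(Z)$.

\emph{Case a: $\rho$ is a limit cardinal.} Let $Y_0$ be a new set of cardinality $\nu^+$. As in Proposition \ref{smooth}, we choose decreasing sets $Y_i$ with $|Y_0-Y_i|\leq\nu$, and coherent $\sq$-embeddings $g_i:B(Z_i\cup Y_i)\to A_i$ over $D_i$. At a successor, apply Claim \ref{discard} to a $\sq$-submodel of $A_{i+1}$ of cardinality $\nu^+$ that includes $D_{i+1}$ and the range of $g_i$. Since $\nu^+<\rho$, the resulting extension of this submodel embeds over it into $A_{i+1}$. At limits, and at the end, use Proposition \ref{smooth}. We obtain a $\sq$-embedding $B(Z\cup Y_\sigma)\to N$ over $D$ whose range lies in $A$. This gives $D'$.

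\emph{Case b: $\rho$ is a successor.} We may take $\rho=\nu^+$. Then $\nu\geq\chi$, so the induction hypothesis holds for $\nu$. By Claim \ref{absorb}, it suffices to realize in $A$ every type $p$ over a model $D$ as above.

For some $i$, the type $p$ is realized in $B(Z_i\cup Y')$ for every infinite $Y'$ disjoint from $Z$. Choose an isomorphism $g:B(Z_i\cup Y)\to A_i$ over $D_i$. Apply Claim \ref{discard} to $g$ and the inclusion of $D$ in $N$. We get a $\sq$-embedding of $B(Z\cup Y')$ over $D$ that maps $B(Z_i\cup Y')$ into $A_i$. So $A_i$ contains a realization of $p$.
\end{proof}

An AEC in $\chi$ generates a unique AEC with $LST$-number $\chi$, whose models are the directed unions of the given ones \cite[II.1.23]{shh}.

\begin{definition}
$K^*$ is the AEC generated by the free models of cardinality $\chi$ under $\sq$.
\end{definition}

Clearly $K^*\subseteq K$, and the order of $K^*$ implies $\preceq$. Free models of cardinality at least $\chi$ belong to $K^*$. By Proposition \ref{smooth}, the order of $K^*$ agrees with $\sq$ on them, so we denote it by $\sq$ too. Taking directed unions of big models in Theorem \ref{agree}, we get:

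\begin{corollary}\label{above}
$K_{\geq\mu}\subseteq K^*$, and $\preceq$ and $\sq$ agree on $K_{\geq\mu}$.
\end{corollary}

\section{Categoricity in Large Cardinals}

Let $A\sq M$ be in $K^*$, with $A$ free. We say that $p\in S(A)$ is \emph{locally realized} in $M$ when a single $b\in M$ realizes $p\rest A_0$ for every $A_0\sq A$ of cardinality $\chi$.

\begin{proposition}\label{criterion}
Let $M\in K^*$ with $|M|>\chi$. Suppose that for every free $A\sq M$ with $\chi\leq|A|<|M|$, every type over $A$ is locally realized in $M$. Then $M$ is free.
\end{proposition}

\begin{proof}
We show by induction on $\rho\in[\chi,|M|)$ that every subset of $M$ of cardinality $\rho$ lies in a model $D$ such that $D\fr D'\sq M$ for some $D'$ of cardinality $\rho$.

First, the subset lies in a free $\sq$-submodel of cardinality $\rho$. For $\rho=\chi$ this is clear, and for $\rho>\chi$ we take the union of a $\fr$-chain of smaller models. So by Corollary \ref{tame}, every type over a free $\sq$-submodel of cardinality $\rho$ is realized in another one. Now Theorem \ref{unions} and Claim \ref{absorb} give $D'$.

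It follows that $M$ is the union of a $\fr$-chain.
\end{proof}

We describe a construction that will be used twice. Suppose that $p\in S(A)$ is not locally realized in $M$. Let $d\in D\sqsupseteq A$ realize $p$, where $|D|=|A|$. For each $b\in M$ choose $A_b\sq A$ of cardinality $\chi$ over which $b$ and $d$ have different types.

Form a structure $\fA$ from $M$ and $D$, with common part $A$ and a constant for $d$. Add $\chi$ functions that assign to each finite tuple enumerations of $\sq$-submodels of $A$, $M$ and $D$ of cardinality $\chi$. We choose these submodels to increase with the tuple and to cover the three models. The first of the three is included in the other two, and it includes $A_b$ for each $b\in M$ in the tuple. Finally add Skolem functions.

In a structure given by Fact \ref{morley}, the corresponding parts $A',M',D'$ are directed unions of copies of these submodels. So they belong to $K^*$, $A'\sq M'$, $A'\sq D'$, and
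\begin{itemize}
\item[$(\circ)$] every $b\in M'$ differs in type from $d$ over some $\sq$-submodel of $A'$.
\end{itemize}

\begin{proposition}\label{far}
Let $A\sq M$ be in $K^*$, with $A$ free and $|M|\geq\beth_{\kappa^+}(|A|)$. Then every type over $A$ is locally realized in $M$.
\end{proposition}

\begin{proof}
Otherwise, apply the construction with $P=M$, $Q=D$ and $\nu=\mu$. Then $M'$ is big, hence free, while $A'$ and $D'$ have cardinality $\chi$. So $D'$ has a $\sq$-embedding into $M'$ over $A'$. The image of $d$ contradicts $(\circ)$.
\end{proof}

\begin{corollary}\label{tail}
$K$ is categorical in all sufficiently large cardinals.
\end{corollary}

\begin{proof}
There are unboundedly many $\nu\geq\mu$ such that $\beth_{\kappa^+}(\rho)\leq\nu$ for all $\rho<\nu$. By Corollary \ref{above} and Propositions \ref{criterion} and \ref{far}, every model of such a cardinality is free. Now apply Fact \ref{eventual}.
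\end{proof}

\section{Non-Forking and the Upward Transfer}

\begin{hypothesis}\label{nu}
In this section, $\nu\geq\mu$ and $K$ is categorical in $\nu$ and in $\nu^+$. So the models of these cardinalities are free, and $\preceq$ is $\sq$ on them.
\end{hypothesis}

Let $A\in K_\nu$, and let $A_0\sq A$ have cardinality $\chi$. Present $(A_0,A)$ as $(B(Z_0),B(Z))$, and let $Y$ be a new set of cardinality $\chi$. A type over $A$ is \emph{based on} $A_0$ when it is realized in $B(Z_0\cup Y)$. By Proposition \ref{stationary}, every type over $A_0$ has exactly one such extension.

The notion does not depend on the presentation. To see this, let $f$ be an automorphism of the pair, and let $p$ be based on $A_0$. For cofinally many $Z_1\subseteq Z$ of cardinality $\chi$, the map $f$ preserves $B(Z_1)$, and its restriction extends to the free square with top $B(Z_1\cup Y)$. Then $f(p)\rest B(Z_1)$ is realized in $B(Z_0\cup Y)$. By Proposition \ref{stationary} and Corollary \ref{tame}, $f(p)$ is based on $A_0$.

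Every $p\in S(A)$ is based on some $A_0$, and then on every $A_1\sq A$ of cardinality $\chi$ with $A_0\fr A_1$. If $A\preceq A'\in K_\nu$, then a type over $A'$ based on $A_0$ restricts to a type over $A$ based on $A_0$. This is clear when $A\fr A'$, and the general case follows by passing to a $\fr$-extension of $A'$.

So $p$ has a well-defined \emph{non-forking extension} $p\up A'$: the extension of $p$ that is based on the models on which $p$ is based.

\begin{proposition}\label{frame}
For models in $K_\nu$, the following hold.
\begin{enumerate}[(a)]
\item Conjugation: $(A,p)\cong(A',p\up A')$.
\item Continuity: a type over a directed union is determined by its restrictions to the members of the union.
\item Local character: if $q$ is a type over the union of a chain $\gen{N_k:k<\omega}$, then $q$ is the non-forking extension of some $q\rest N_k$.
\item Let $A\preceq A'$ and $q\in S(A')$. If every restriction of $q$ to a $\sq$-submodel of cardinality $\chi$ is realized in $A$, then $q=(q\rest A)\up A'$.
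\end{enumerate}
\end{proposition}

\begin{proof}
(a) Take an isomorphism over a model on which $p$ is based.

(b) By induction on the size of the directed set, it suffices to treat a chain of regular length $\sigma$. Two distinct types differ over a submodel $S$ of cardinality $\chi$. If $\sigma>\chi$, then $S$ lies in a member of the chain. Otherwise, cover $S$ by a $\fr$-chain as in $(\ddagger)$. By Corollary \ref{tame}, the types differ over a member of that chain.

(c) Let $N=\bigcup_kN_k$. Fix a presentation $N=B(Z)$ in which $q$ is based on $B(Z_0)$. By bookkeeping, choose a $\fr$-chain of models $D_k\sq N_k$ of cardinality $\chi$ whose union $D$ has the form $B(Z_1)$ with $Z_0\subseteq Z_1$. Then $q$ is based on $D$.

Now take a presentation of the chain $D_0\fr D_1\fr\cdots D\fr N$. In it, a realization of $q$ has its finite support in the generators of $D$ and in new points. So $q$ is based on some $D_k$.

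(d) Let $A=B(Z)$ and $A'\fr B(Z\cup X)$, where $|X|=\nu$. Let $A_1\sq A'$ have cardinality $\chi$. Choose $Z_0\subseteq Z$ of cardinality $\chi$ such that $A_1\subseteq B(Z_0\cup X)$ and $q\rest A$ is realized by some $c\in B(Z_0\cup Y)$, with $Y$ new. Then $c$ realizes $(q\rest A)\up A'$.

Let $b\in A$ realize $q$ over a submodel that includes $A_1\cup B(Z_0)$. Then $b$ and $c$ have the same type over $B(Z_0)$. By Proposition \ref{stationary}, they have the same type over $B(Z_0\cup X)$, and so over $A_1$. Now apply Corollary \ref{tame}.
\end{proof}

The next claim is a form of Shelah's weak unidimensionality \cite[III.2]{shh}.

\begin{claim}\label{two}
If $A\prec A'$ are in $K_\nu$, then every non-algebraic $p\in S(A)$ has at least two extensions to $A'$.
\end{claim}

\begin{proof}
Suppose not. By conjugation, there is a continuous chain $\gen{A_\alpha:\alpha<\nu^+}$ with $A_0=A$ and $(A_\alpha,A_{\alpha+1},p\up A_\alpha)\cong(A,A',p)$. Its union is free of cardinality $\nu^+$, so it contains a realization $c$ of $p$. By induction, using continuity at limits, $c$ realizes every $p\up A_\alpha$. These types are non-algebraic. But $c$ belongs to some $A_\alpha$.
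\end{proof}

\begin{proposition}\label{omega}
If $N_0\prec N_1\prec\cdots$ are in $K_\nu$, then $\bigcup_kN_k$ realizes every type over $N_0$.
\end{proposition}

\begin{proof}
Suppose that $p_0$ is omitted. Then all its extensions to the models $N_k$ are non-algebraic. By Claim \ref{two}, choose increasing types $p_k\in S(N_k)$ with $p_{k+1}\neq p_k\up N_{k+1}$. By amalgamation, an increasing $\omega$-sequence of types has an upper bound: take the direct limit of models realizing them. This upper bound contradicts local character.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $M\in K$ with $|M|\geq\max\{\mu,H\}$. By Corollary \ref{above}, $M\in K^*$. We verify the assumption of Proposition \ref{criterion}. Let $A\sq M$ be free with $\chi\leq|A|<|M|$. If $|A|<H$, then $\beth_{\kappa^+}(|A|)=H$, and Proposition \ref{far} applies.

Suppose that $|A|\geq H$ and that some type over $A$ is not locally realized in $M$. Choose a strictly increasing chain $A=N_0\sq N_1\sq\cdots\sq M$. Apply the construction of Section 8, treating each $N_k$ as we treated $M$, and naming an element of each $N_{k+1}-N_k$. Take $P=A$ and $Q=\emptyset$, and take $\nu$ as in Hypothesis \ref{nu}; such a $\nu$ exists by Corollary \ref{tail}. We obtain a strictly increasing $\omega$-chain in $K_\nu$ starting at $A'$. By $(\circ)$, its union omits the type of $d$ over $A'$. This contradicts Proposition \ref{omega}.

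So $M$ is free, and free models of the same cardinality are isomorphic.
\end{proof}

\section{The Downward Transfer for Definable Classes}

\begin{hypothesis}
In this section, $K$ is definable from a bounded subset of $\kappa$, which we may assume lies in $W$. We fix a model $M\in K$ with universe $H$, a regular cardinal $\nu\geq\max\{\mu,H\}$, and, in $W$, a normal measure $U$ on a cardinal $\kappa_*$ with $\chi<\kappa_*<\kappa$.
\end{hypothesis}

Our aim is to prove $M\in K^*$. We do not know that $M$ has a big extension. Instead we attach many long indiscernible sequences to a small submodel $A$ of $M$. The point will be that a type over these sequences is realized in $A$ once a few of them are discarded.

By the presentation theorem, expand $M$ by $\lambda$ functions so that every substructure is a $\preceq$-submodel. We write $\gen S$ for the substructure generated by $S$. To avoid confusion with types, we call quantifier-free types \emph{diagrams}.

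A structure in the expanded vocabulary is \emph{admissible} when its finitely generated substructures are in $K$ and the inclusions between them are strong. Then the same holds for all its substructures. By Theorem \ref{A} and Corollary \ref{above}, those of cardinality at least $\nu$ are free, and the inclusions between them are $\sq$-embeddings.

\subsection*{Homogeneous sets}
Let $\omega\leq\eps<\kappa^+$, and let $s=(\delta_0>\dots>\delta_{n-1})$ be a nonempty sequence of ordinals below $\kappa_*$. By induction on $n$, we choose sets $L(\eps,s)\subseteq M$ with no last element. We denote the tuple of the first $n$ elements of $L(\eps,s)$ by $z(\eps,s)$, and the union of all the tuples $z(\eps',s')$ of length less than $n$ by $Z_{<n}$. We require:
\begin{enumerate}
\item $L(\eps,s)\subseteq\beth_{\eps+\omega(\delta_0+2)}$ and $|L(\eps,s)|=\beth_{\eps+\omega(\delta_{n-1}+1)}$,
\item $L(\eps,s)\subseteq L(\eps,s\rest m)$ for $0<m<n$, and
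\item all increasing $n$-tuples from $L(\eps,s)$ have the same diagram over $\beth_\eps\cup Z_{<n}$.
\end{enumerate}
Since $|Z_{<n}|\leq\kappa^+\leq\beth_\eps$, the Erd\H os--Rado theorem provides these sets. A \emph{stack} is a finite sequence $\gen{(\eps_i,s_i):i<k}$ such that the $\eps_i$ increase and $L(\eps_i,s_i\rest1)\subseteq\beth_{\eps_{i+1}}$.

\begin{claim}\label{stack}
Consider a stack of length $k$ in which every $s_i$ has length $n+k$. Let $\bar x_i$ be an increasing $n$-tuple from $L(\eps_i,s_i)$. Then the diagram of $\bar x_0\dots\bar x_{k-1}$ over $\beth_{\eps_0}\cup Z_{<n}$ does not depend on the choice of the tuples.
\end{claim}

\begin{proof}
Replace $\bar x_{k-1}$ by $z(\eps_{k-1},s_{k-1}\rest n)$. Then replace $\bar x_{k-2}$ by the first $n$ entries of $z(\eps_{k-2},s_{k-2}\rest(n+1))$, and so on. By (3), no replacement changes the diagram.
\end{proof}

For $S\subseteq\beth_\eps$ of cardinality $\kappa_*$, let $A=A(S,\eps)$ be the substructure generated by $S$ and all the tuples $z(\eps+\gamma,s)$ with $\gamma<\kappa_*\cdot2$. Let $\fA$ be a structure with universe $\kappa_*$, in a vocabulary of cardinality $\lambda$, that carries a copy of $A$ and the functions
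$$s\mapsto z(\eps,s),\qquad(\alpha,s)\mapsto z(\eps+\kappa_*+\alpha,s).$$

\subsection*{Iterated ultrapowers}
To follow the sets $L$ along infinite descending sequences, we iterate $U$ along a linear order, as in \cite{gai}.

Let $\fA\in W[G\rest R]$ with $R\in W$ small, and let $\Lambda\in W$ be a linear order of cardinality at most $\chi^+$. For finite $u\subseteq\Lambda$, let $j_u$ be the ultrapower embedding of $W$ by the Fubini power of $U$ on increasing $u$-tuples. The direct limit $R_\Lambda$ of the sets $j_u(R)$ is small. In $W$, identify it with a subset of $\kappa$, by a map that is the identity on $R$. As in Proposition \ref{lift}, the embeddings $j_u$ and the maps between them lift to the extensions by $G\rest j_u(R)$.

Let $\fA_\Lambda$ be the direct limit of the structures $j_u(\fA)$. It is an elementary extension of $\fA$, and it contains a copy of $\Lambda$, given by the classes of the coordinate functions. By elementarity:
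\begin{itemize}
\item[(\L)] a formula that holds in $\fA$ of all increasing tuples from a set in $U$ holds in $\fA_\Lambda$ of all increasing tuples from $\Lambda$.
\end{itemize}

\begin{claim}\label{copies}
Let $u\subseteq\Lambda$ be finite, let $\Lambda'\subseteq\Lambda$ lie above $u$, and let $P\subseteq\kappa_*$ have cardinality at most $\chi$, where $\Lambda',P\in W$. For a tuple $s$, let $x(s)$ be its diagram over $P\cup\Lambda'$ in $\fA_\Lambda$.

Then there are a small $R_0\subseteq\kappa$, a Cohen name $\dot x\in W[G\rest R_0]$, and increasing tuples $s_i$ from $\kappa_*$, for $i<\kappa_*$, with the following property. The diagrams $x(u)$ and $x(s_i)$ are the values of $\dot x$ at filters read from $G$ along a family, lying in $W$, of disjoint sets of coordinates outside $R_0$.
\end{claim}

\begin{proof}
In $W$, choose a nice name for the truth value in $\fA$ of each instance of a quantifier-free formula. Such a name is given by an $\omega$-sequence of coordinates together with its \emph{shape}, which is a nice $Fn(\omega,2)$-name. So $x(u)$ is given by a sequence of $\chi^+$ shapes and a sequence of coordinates $r:\chi^+\to R_\Lambda$. For $s$ from $\kappa_*$, the diagram $x(s)$ is given in the same way by shapes and some $r_s:\chi^+\to R_{\Lambda'}$.

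Since $u$ lies below $\Lambda'$, we can apply \L o\'s's theorem in $W$ to the coordinates in $u$. By $\kappa_*$-completeness, the following hold for almost all $s$: the shapes for $s$ and $u$ agree, $r_s$ and $r$ have the same pattern of equalities, and $r_s(\xi)=r(\xi)$ whenever $r(\xi)\in R_{\Lambda'}$.

Put $R_0=\mathrm{ran}(r)\cap R_{\Lambda'}$. For each remaining $\xi$, the function $s\mapsto r_s(\xi)$ takes no single value almost everywhere. So almost everywhere it avoids any given set of fewer than $\kappa_*$ coordinates. Choose the $s_i$ recursively, avoiding $R_0$ and the coordinates already used.
\end{proof}

By genericity, each Cohen condition belongs to the filter of $s_i$ for $\kappa_*$ many $i$. So by Fact \ref{forcing}(a), a property that is definable from parameters in $W$, and holds of every $x(s_i)$, holds of $x(u)$.

Since $K$ is definable, admissibility is such a property. Hence the substructure of $\fA_\Lambda$ generated by $A$ and the values of the functions $z$ on tuples from $\Lambda$ is admissible. Call it $A^+$.

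\subsection*{The sequences}
Let $\Lambda$ include consecutive blocks, indexed in order by $t\in\{-1\}\cup\chi^+\cup\{\infty\}$, each of the form
$$\alpha_t<\dots<\delta_{t,2}<\delta_{t,1}<\delta_{t,0}.$$
Write $s_{t,m}=(\delta_{t,0},\dots,\delta_{t,m-1})$. In $A^+$, put
$$z_{\infty,m}=z(\eps,s_{\infty,m}),\qquad z_{t,m}=z(\eps+\kappa_*+\alpha_t,s_{t,m})\quad(t\neq\infty).$$
If we substitute an increasing tuple of uncountable cardinals for finitely many points of $\Lambda$, these pairs form a stack, with the pair for $\infty$ at the bottom.

So Claim \ref{stack} and (\L) yield a structure $\mathcal M$, generated over $A^+$ by mutually indiscernible sequences $X_t$, as follows. Over any finite subset of $A^+$, increasing tuples from the $X_t$ have the diagram of corresponding subtuples of the $z_{t,m}$, for all large $m$. We give $X_{-1}$ order type $\nu^+$, and the other sequences order type $\nu$. The finitely generated substructures of $\mathcal M$ are isomorphic to substructures of $A^+$, so $\mathcal M$ is admissible.

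Write $Y=X_\infty$ and $X_{\geq t}=\bigcup\{X_{t'}:t\leq t'<\chi^+\}$. Now apply Claim \ref{stack} to the stacks without $\infty$. For almost all substitutions, the set $\beth_{\eps_0}$ includes any given generator of $A$ and all the tuples $z(\eps,s)$. Therefore:
\begin{itemize}
\item[$(\star)$] let $\bar x$ be a finite tuple from the $X_{t'}$ with $t'<t$, and let $w\subseteq X_{\geq t}$ be finite. Then for all large $m$, $\bar x$ has the same diagram over $A\cup Y\cup w$ as the corresponding tuple from the $z_{t',m}$.
\end{itemize}

\begin{claim}\label{real}
Let $t<\chi^+$, and let $e$ be generated by $A$ and finitely many tuples $z_{t',m}$ with $t'<t$. Let $A_0\subseteq A$ have cardinality $\chi$. Then the type of $e$ over $N=\gen{A_0\cup X_{\geq t}\cup Y}$ is realized in $A$.
\end{claim}

\begin{proof}
Enlarging $A_0$, we assume that it is $P\cap A$ for some $P\in W$ of cardinality $\chi$, and that it includes the parameters of $e$.

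First, the elements of $A$ realize at most $\chi^+$ types over $N$. Indeed, suppose that $b,b'\in A$ have different types over $N$. They differ over a $\sq$-submodel of cardinality $\chi$. Suitable order embeddings of the sequences into themselves induce an embedding of $\mathcal M$ into itself over $A^+$, and pull this submodel back into the structure generated by $A_0$ and the first $\chi^+$ points of each sequence in $N$. So $b,b'$ differ over one fixed free model of cardinality $\chi^+$.

Write $e=e(u)$, a term in $P$ and a finite $u\subseteq\Lambda$. Let $\Lambda'$ consist of the blocks from $t$ on, including $\infty$. Apply Claim \ref{copies}. The elements $e(s_i)$ lie in $A$. Whether two of the elements $e(u),e(s_i)$ have the same type over $N$ is a definable property of the two diagrams. So by Fact \ref{forcing}(a), it is decided over $W[G\rest R_0]$ by a pair of conditions, one from each of the two filters.

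Let $\Delta$ be the set of conditions $q$ such that some pair $(q,q')$ forces the types to be equal. This set is dense: any condition belongs to the filters of $\kappa_*$ many $s_i$, and two of the corresponding elements have the same type. So the filter of $u$ contains some $q\in\Delta$. The matching $q'$ belongs to the filter of some $s_i$. Then $e(s_i)$ is as required.
\end{proof}

\begin{proposition}\label{constants}
Let $A_0\subseteq A$ have cardinality $\chi$, let $0\leq t<\chi^+$, and let $p$ be a type over $\gen{A_0\cup X_{\geq t}}$. Then for some $t'\in[t,\chi^+)$, the restriction of $p$ to $\gen{A_0\cup X_{\geq t'}}$ is realized in $A$.
\end{proposition}

\begin{proof}
The model $\gen{A_0\cup X_{-1}\cup X_{\geq t}}$ is free of cardinality $\nu^+$, so it contains a realization $c$ of $p$. Choose $t'\geq t$ such that $c$ is a term in $A_0$ and the sequences with index less than $t'$.

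For finite $w\subseteq X_{\geq t'}$, put $D_w=\gen{A\cup Y\cup w}$. Let $q$ be the type of $c$ over $D_\emptyset$. By $(\star)$, there is an element $e_w$, of the kind considered in Claim \ref{real} for $t'$, with the same diagram over $D_w$ as $c$. So it has the same type over $D_w$ as $c$.

Both $e_w$ and $e_\emptyset$ realize $q$. By Claim \ref{real} and Proposition \ref{frame}(d), both realize $q\up D_w$. Hence $c$ and $e_\emptyset$ have the same type over every $D_w$. By continuity, they have the same type over $\gen{A\cup Y\cup X_{\geq t'}}$. Now apply Claim \ref{real} to $e_\emptyset$.
\end{proof}

\begin{proposition}\label{inside}
$A\in K^*$ and $A\sq\gen{A\cup X_{\geq0}}$.
\end{proposition}

\begin{proof}
Let $A_0$ be a substructure of $A$ of cardinality $\chi$. It suffices to find a $\sq$-submodel of $\gen{A\cup X_{\geq0}}$ of cardinality $\chi$ between $A_0$ and $A$, since $A$ is then the directed union of such submodels.

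Put $D_0=\gen{A_0\cup X_{\geq0}}$, and choose $D=\{d_i:i<\chi\}\sq D_0$ including $A_0$. For $i\leq\chi$, we choose continuous increasing sequences of substructures $A_i\subseteq A$ of cardinality $\chi$, ordinals $t_i<\chi^+$, and models $D_i\in K_\nu$, together with embeddings
$$g_i:\gen{A_i\cup X_{\geq t_i}}\to D_i.$$
We require that $g_i$ agrees with $g_k$ on $\gen{A_k\cup X_{\geq t_i}}$ for $k<i$, and that $d_i\in g_{i+1}[A_{i+1}]$.

Let $t_0=0$, and let $g_0$ be the identity. At a limit, the requirements determine the choices. At a successor, pull back the type of $d_i$ over the range of $g_i$. By Proposition \ref{constants}, some $c\in A$ realizes its restriction to some $\gen{A_i\cup X_{\geq t_{i+1}}}$. Put $A_{i+1}=\gen{A_i\cup\{c\}}$, and amalgamate so that $g_{i+1}(c)=d_i$.

In the end, $D\sq D_\chi$, $D\subseteq g_\chi[A_\chi]$, and $g_\chi$ is a $\sq$-embedding that fixes $A_0$. So $g_\chi^{-1}[D]$ is as required.
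\end{proof}

\begin{claim}\label{cohere}
Let $A=A(S,\eps)$ and $A'=A(S',\eps')$, where $A\subseteq S'$ and $\eps+\kappa_*\cdot2\leq\eps'$. Then $A\sq A'$.
\end{claim}

\begin{proof}
Use one structure $\fA$ for both, and let $\Lambda$ consist of the blocks for $A$ followed by the blocks for $A'$. We obtain sequences $X=X_{\geq0}$ over $A$ and $X'=X'_{\geq0}$ over $A'$. The two families of pairs together still form stacks. So the same construction gives an admissible structure $\gen{A\cup X\cup X'}$.

By Proposition \ref{inside}, $A\sq\gen{A\cup X}\sq\gen{A\cup X\cup X'}$. By coherence, $A\sq\gen{A\cup X'}$, and hence $A\sq\gen{A'\cup X'}$. By Proposition \ref{inside} again, $A'\sq\gen{A'\cup X'}$. So $A\sq A'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The cofinality of $H$ is $\kappa^+$, so every small subset of $M$ is included in some $\beth_\eps$ with $\eps<\kappa^+$. By induction on the size of a finite set $w\subseteq M$, choose $A_w=A(S_w,\eps_w)$ such that $w\subseteq S_w$, and the assumptions of Claim \ref{cohere} hold for $A_v$ and $A_w$ whenever $v\subsetneq w$. This is a $\sq$-directed system in $K^*$ with union $M$. So $M\in K^*$.

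For $\rho<H$ we have $\beth_{\kappa^+}(\rho)=H$. So $M$ is free, by Propositions \ref{far} and \ref{criterion}. Since $M$ was an arbitrary model of cardinality $H$, the class $K$ is categorical in $H$. Now apply Theorem \ref{A} with $\mu=H$.
\end{proof}

\section{Continuations}

Definability was used only in Section 10, to pass from the diagrams realized in $M$ to their generic limits.

\begin{question}
Does Theorem \ref{B} hold without definability?
\end{question}

By the last paragraph of the proof of Theorem \ref{B}, it would suffice to show that every model of cardinality $H$ belongs to $K^*$.

\begin{question}
Is Conjecture \ref{conj} consistent for all $LST$-numbers at once, at least for definable classes? Is a large cardinal needed for Corollary \ref{C}?
\end{question}

\begin{thebibliography}{99}
\bibitem{bd} S. Ben-David, \emph{On Shelah's compactness of cardinals}, Israel J. Math. 31 (1978).
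\bibitem{bova} W. Boney and S. Vasey, \emph{Categoricity and infinitary logics}, arXiv:1508.03316.
\bibitem{ekme} P. Eklof and A. Mekler, \emph{Almost Free Modules}, revised edition, North-Holland, 2002.
\bibitem{gai} H. Gaifman, \emph{Elementary embeddings of models of set-theory and certain subtheories}, Proc. Sympos. Pure Math. 13, Part II, 1974.
\bibitem{grva} R. Grossberg and M. VanDieren, \emph{Shelah's categoricity conjecture from a successor for tame abstract elementary classes}, J. Symbolic Logic 71 (2006).
\bibitem{har} V. Harnik, \emph{On the existence of saturated models of stable theories}, Proc. Amer. Math. Soc. 52 (1975).
\bibitem{jar} A. Jarden, \emph{Tameness, uniqueness triples and amalgamation}, Ann. Pure Appl. Logic 167 (2016).
\bibitem{kosh} O. Kolman and S. Shelah, \emph{Categoricity of theories in $L_{\kappa,\omega}$, when $\kappa$ is a measurable cardinal. Part 1}, Fund. Math. 151 (1996).
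\bibitem{kue} D. Kueker, \emph{Abstract elementary classes and infinitary logics}, Ann. Pure Appl. Logic 156 (2008).
\bibitem{may} J. P. May, \emph{Simplicial Objects in Algebraic Topology}, Van Nostrand, 1967.
\bibitem{oa1} OpenAI, \emph{A CH obstruction to a prescribed categoricity threshold}, preprint, September 24, 2026, github.com/openai/math.
\bibitem{oa2} OpenAI, \emph{Eventual categoricity for abstract elementary classes}, preprint, September 24, 2026, github.com/openai/math.
\bibitem{sh87} S. Shelah, \emph{Classification theory for nonelementary classes, I}, Parts A and B, Israel J. Math. 46 (1983).
\bibitem{shc} S. Shelah, \emph{Classification Theory}, second edition, North-Holland, 1990.
\bibitem{shh} S. Shelah, \emph{Classification Theory for Abstract Elementary Classes}, College Publications, 2009.
\bibitem{shva} S. Shelah and S. Vasey, \emph{Categoricity and multidimensional diagrams}, J. Eur. Math. Soc. 26 (2024), 2301--2372.
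\end{thebibliography}

\end{document}
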